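\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\mathbf H}
\newcommand{\La}{\Lambda}
\newcommand{\ol}{\overline}
\newcommand{\oeta}{{\bar\eta}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pD}{{}^{\mathfrak p}\!D}
\newcommand{\pH}{{}^{\mathfrak p}\!H}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
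\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dimtrg}{dim.trg}

\begin{document}

\title[Perfectoid smoothness]{Perfectoid smoothness: The formal criterion and Poincar\'e duality.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a formally smooth morphism of perfectoid spaces, compactifiable and of finite transcendence dimension, is $\ell$-cohomologically smooth for every $\ell\neq p$. In particular, every neighborhood retract of a perfectoid ball satisfies Poincar\'e duality and Artin vanishing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed subscheme $X$ of affine space over a field is smooth exactly when its formal neighborhood retracts onto it. This is a case of Grothendieck's infinitesimal criterion: formally smooth morphisms of finite presentation are smooth. Poincar\'e duality for $X$ thus follows from a lifting property of its functor of points.

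Fix primes $\ell\neq p$. Perfectoid spaces have neither differentials nor nilpotents, and each side of the criterion has been given a substitute.

\begin{definition}(\cite[\S IV.3]{FS})
A map $X\to S$ of perfectoid spaces of characteristic $p$ is \emph{formally smooth} if the following holds. Let $Y$ be an affinoid perfectoid space over $S$, let $Y_0\subseteq Y$ be Zariski closed, and let $Y_0\to X$ be a map over $S$. Then there are an \'etale map $Y'\to Y$ whose image contains $Y_0$, and an $S$-map $Y'\to X$ that agrees with the given one on $Y'\times_Y Y_0$.
\end{definition}

\begin{definition}(\cite[\S 23]{Sch})
A compactifiable map $f:X\to S$ with locally finite $\dimtrg$ is \emph{$\ell$-cohomologically smooth} if, after every base change, $f^!\F_\ell$ is invertible and $f^!\cong f^!\F_\ell\otimes f^*$.
\end{definition}

\begin{question}\label{question}
Does Grothendieck's criterion hold for perfectoid spaces? For instance, is a formally smooth Zariski closed subset of the perfectoid ball $\B^n_C$ cohomologically smooth?
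\end{question}

There are two reasons for doubt. First, Zariski closed subsets of $\B^n_C$ are far from being varieties. Gleason \cite{Gle} found nonempty ones with no $C$-points. One of them has Krull dimension $0$ and nonzero $H^1$, which refutes a vanishing conjecture of Hansen. Dine and Garzella \cite{DG} extended this construction, and ask whether such sets can support a reasonable geometry of finite type. Second, formal smoothness is modeled on absolute neighborhood retracts, and the topological analogue of the criterion is false: a tripod is a retract of the plane.

The closest positive result is due to Fargues and Scholze. In proving their Jacobian criterion \cite[\S IV.4]{FS}, they deduce from formal smoothness and finite dimensionality that the constant sheaf is universally locally acyclic. This much also holds for the tripod. They obtain the invertibility of the dualizing complex from a deformation to the normal cone, which is available for their particular moduli spaces. We show that invertibility is automatic.

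\begin{theorem}\label{main}
Let $f:X\to S$ be a compactifiable map of perfectoid spaces of characteristic $p$ with locally finite $\dimtrg$. If $f$ is formally smooth, then $f$ is $\ell$-cohomologically smooth for every $\ell\neq p$.
\end{theorem}

Both finiteness hypotheses are part of the definition of cohomological smoothness, so neither can be dropped. We do not assume that $X$ embeds in a ball of finite dimension. Over a field, the proof also shows that the vanishing which fails in Gleason's example is restored.

\begin{theorem}\label{field}
Let $C$ be an algebraically closed perfectoid field of characteristic $p$. Let $X$ be a connected retract of a rational subset of $\B^n_C$, of Krull dimension $d$. Then:
\begin{enumerate}
\item every nonempty open subset of $X$ has Krull dimension $d$;
\item the dualizing complex of $X$ is \'etale locally $\F_\ell[2d]$;
\item $H^i_{\text{\'et}}(X,\F_\ell)=0$ for $i>d$.
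\end{enumerate}
\end{theorem}

\begin{remark}
We do not claim that $X$ is locally the perfection of a smooth rigid space. Our argument uses functions on $X$, and we do not know whether Theorem \ref{main} holds for all locally spatial diamonds.
\end{remark}

Here is an outline of the proof. A retraction $r$ provides self-maps $T(x)=r(x+c)$ close to the identity. They act trivially on cohomology, and they move every point which is not generic in a suitable sense. In algebraic geometry one would conclude by transversality. Here transversality is unavailable: as Gleason's example suggests, we have no control over the dimension of the fibers of $T$.

We replace it by a Runge theorem: in the top degree, cohomology classes extend from Weierstrass subsets. A class can therefore be prescribed independently at a point $\xi$ and on $T^{-1}(\xi)$. But $T$ acts trivially, so the second value determines the first, and the first must vanish. This gives half of the vanishing needed for Poincar\'e duality, and Verdier duality gives the other half. It remains to construct local orientations, which we do by a Hartogs extension argument.

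The Runge theorem is an analogue of a theorem of Andreotti and Narasimhan \cite{AN}. Our continuity arguments follow the pattern of the non-characteristic deformation lemma \cite[\S 2.7]{KS}.

\section{Preparations}

Put $\La=\F_\ell$. All spaces have characteristic $p$ and all functors on sheaves are derived. We write $\omega=f^!\La$ for the dualizing complex and $\D$ for Verdier duality. We use the following facts from \cite[\S IV.2]{FS}, for $f$ compactifiable with finite $\dimtrg$.
\begin{itemize}
\item A complex $A$ is universally locally acyclic (ULA) if and only if it is overconvergent and, after any base change, $f_!j_!j^*A$ is perfect-constructible for every separated \'etale $j$ with $fj$ quasicompact.
\item If $A$ is ULA, then $\D A$ is ULA and commutes with base change, and $\D\D A=A$.
\item The map $f$ is cohomologically smooth if and only if $\La$ is ULA and $\omega$ is invertible.
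\end{itemize}

\subsection{Retracts.}
Call an \'etale map of affinoid perfectoid spaces \emph{standard} if it is a composite of rational embeddings, finite \'etale maps, and generic fibers of affine \'etale maps to $\Spf\cO^+$. Standard maps form a basis of the \'etale site, and they descend through cofiltered limits, cf.\ \cite[\S 6]{Sch}.

\begin{definition}
Let $f:W\to S$ be a map of affinoid perfectoid spaces with finite $\dimtrg$. We call $W$ a \emph{retract} over $S$ if:
\begin{enumerate}
\item[(a)] $\cO^+(W)$ is the smallest ring of integral elements containing $\cO^+(S)$ and finitely many functions $v_1,\dots,v_N$;
\item[(b)] $W$ is a retract, over $S$, of $B\times\B^I$, where $B$ is standard over some $\B^n_S$ and $I$ is a set.
\end{enumerate}
\end{definition}

Retracts are stable under base change. If $U\to W$ is standard, then $U$ is a retract: pull it back along the retraction.

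\begin{lemma}\label{local}
In Theorem \ref{main}, $X$ is \'etale locally a retract over an affinoid open of $S$.
\end{lemma}
\begin{proof}
We may assume that $X$ and $S$ are affinoid. In its canonical compactification, $X$ is open and is the intersection of the subsets $\{|v|\le1\}$ for $v\in\cO^+(X)$. So it is a finite such intersection, which gives (a).

Embed $X$ as a Zariski closed subset of $Y=\B^I_S$, with $I=\cO^+(X)$. Formal smoothness gives, around any point of $X$, a standard $Y'\to Y$ and a map $Y'\to X$ extending the projection $X'=X\times_YY'\to X$. Then $X'$ is a retract of $Y'\times_XX'$, which is standard over $Y$.
\end{proof}

A \emph{small homotopy} is an $S$-map $H:W\times\B^1\to W$ with $H_0=\id$ and with every $H^*v_j-v_j$ topologically nilpotent. Part (3) below extends the result of Fargues and Scholze recalled in the introduction.

\begin{lemma}\label{homotopy}
Let $W$ be a retract over $S$.
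\begin{enumerate}
\item If $H$ is a small homotopy, then $T=H_1$ is proper and acts as the identity on $f_!\La$ and on $f_*\La$.
\item There are a space $B$, standard over a ball of finite dimension, a proper map $i:W\to B$, and a map $r:B\to W$, such that $ri=H_1$ for a small homotopy $H$.
\item The sheaf $\La$ is ULA over $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (a) and the valuative criterion, $(H,\mathrm{pr})$ is a proper endomorphism of $W\times\B^1$. It induces an endomorphism of the pullback of $f_!\La$ to $\B^1_S$. Pullback to $\B^1_S$ is fully faithful, so the fibers at $0$ and $1$ agree. The case of $f_*\La$ is similar.

(2) Let $(i,i'):W\to B\times\B^I$ and $r':B\times\B^I\to W$ be as in (b). Absorbing finitely many coordinates into $B$, we may assume that each $r'^*v_j$ is a function on $B$ modulo topologically nilpotent elements. Put $r=r'(-,0)$ and $H(x,t)=r'(i(x),(1-t)i'(x))$. The map $i$ is proper by (a).

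(3) We may assume that $S$ is strictly totally disconnected. Using finite covers by standard spaces, it suffices to prove that $f_!\La$ is perfect-constructible, or equivalently compact \cite[\S 20]{Sch}. Let $T=ri$. By (1), the counit $T_!T^!\to\id$ induces the identity of
\[\mathrm{RHom}(f_!\La,G)=R\Gamma(W,f^!G).\]
This counit factors through $r_!r^!$. Hence the functor above is a retract of $G\mapsto R\Gamma(W,r_!(fr)^!G)$. The latter commutes with direct sums, because $B\to S$ is cohomologically smooth and $W$ has finite cohomological dimension.
\end{proof}

\subsection{Reductions and dimension.}\label{dimension}
Let $W$ be a retract over $\Spa(C,\cO_C)$, where $C$ is algebraically closed with residue field $k$. By (b), $\cO^+(W)=\cO^\circ(W)$ and the $C$-points are dense in $W$. Put
\[\ol W=\Spec\,\cO^\circ(W)/\cO^{\circ\circ}(W),\qquad \dim W=\dim\ol W,\]
and let $\spe:W\to\ol W$ be the specialization map.

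The ring $\cO(\ol W)$ is reduced and integral over $k[\bar v_1,\dots,\bar v_N]$. So a small homotopy reduces to the projection $\ol W\times\A^1\to\ol W$. By Lemma \ref{homotopy}, $\ol W$ is then a retract of $\ol B$, where $B$ is the perfection of a smooth rigid affinoid. It follows that $\ol W$ is the perfection of an affine scheme of finite type, that it commutes with extension of $C$, and that $\spe$ is surjective.

Until \S\ref{families} we assume that $C$ is \emph{large}: it is algebraically closed and spherically complete, $|C^\times|=\mathbb R_{>0}$, and $k$ is uncountable. These are the hypotheses of Gleason's Nullstellensatz. Every nonarchimedean field of characteristic $p$ has a large extension.

Unless stated otherwise, points have rank one. They form the compact Berkovich space $W^\an$. For a point $\xi$, let $a(\xi)$ be the transcendence degree over $k$ of the residue field of $\cH(\xi)$. Write $\dim x$ for the dimension of the closure of $x\in\ol W$. Since $|C^\times|=\mathbb R_{>0}$, we have $a(\xi)=\dim\spe_U(\xi)$ for some Weierstrass subset $U\ni\xi$.

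If $\ol W$ is irreducible, the supremum norm is multiplicative. Hence, in general, each generic point $x$ of $\ol W$ has a unique preimage, even among points of higher rank, and this preimage has $a=\dim x$. These preimages are the \emph{Shilov points}; every function attains its norm at one of them. Following \cite{BH}, a point is \emph{weakly Shilov} if it is a Shilov point of some rational subset. Let $\dim_\xi W$ be the minimum of $\dim U$ over rational subsets $U\ni\xi$.

We often fix $g=(g_1,\dots,g_s)\in\cO^\circ(W)^s$. We then write $\eta$ for the generic point of $\A^s_k$, and $W_\eta$ for its preimage under $\bar g\circ\spe$ in the adic space $W$. This is the intersection of the subsets $\{|Q(g)|=1\}$, for polynomials $Q$ of Gauss norm $1$. Passing to one of these subsets is called \emph{shrinking the base}. Points of $W_\eta$ have $a\ge s$, and those with $a=s$ have no proper specialization in $W_\eta$.

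\begin{lemma}\label{dim}
\begin{enumerate}
\item A weakly Shilov point $\xi$ with $\dim\spe(\xi)=a(\xi)$ is a Shilov point.
\item We have $\dim W=\max_\xi a(\xi)$. Hence $\xi$ is weakly Shilov if and only if $a(\xi)=\dim_\xi W$, and this condition is \'etale local.
\item For a retract over any base $S$, the locus in $S^\an$ where the geometric fiber has dimension $\le e$ is open. In particular, each $\xi\in W^\an$ has a Berkovich neighborhood of dimension $\dim_\xi W$.
\item Given $u_1,\dots,u_n\in\cO(W)$, there are $c_j\in C$ such that $\{|u_j-c_j|\le1\text{ for all }j\}$ has the same dimension as $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose $g$ of length $a(\xi)$ with $\xi\in W_\eta$. Then $\{\xi\}$ is closed in $W_\eta$. It is also open, since it equals $U_\eta$ for a suitable rational subset $U$ with irreducible reduction. After shrinking the base, it is cut out by an idempotent. So $\spe(\xi)$ is isolated in $\ol W_\eta$.

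(2) It suffices to show that $\dim U\le\dim W$ for $U=\{|f|\le1\}$. The map $\ol U\to\ol W\times\A^1$ is integral. So a Shilov point $\xi$ of $U$ satisfies $\dim\spe_W(\xi)\ge a(\xi)-1$. If $\spe_W(\xi)$ is a generic point, then $\xi$ is a Shilov point of $W$. Otherwise $\dim W>\dim\spe_W(\xi)$. In both cases $a(\xi)\le\dim W$.

(3) A fiber has dimension $\le e$ if and only if any $e+1$ of the $\bar v_j$ satisfy a nonzero polynomial relation on it. Lift such a relation to a polynomial $Q$ over a neighborhood in $S$, with one coefficient equal to $1$. The inequality $|Q(v)|<1$ persists on nearby fibers, and after normalizing $Q$ it gives a relation there. For the last claim, apply this at the Gauss point to a family $\{|f_j|\le|t|\}$ parametrized by an annulus.

(4) We may treat one function $u$ at a time, and assume that $\ol W$ is irreducible of dimension $d$. By spherical completeness we may translate $u$ so that its norm is minimal among its translates. If this norm is at most $1$, we are done. Otherwise rescale, so that $\|u\|=1$ and $\bar u$ is nonconstant. We must then treat $U=\{|u-c|\le\epsilon\}$ for a given $\epsilon<1$.

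Choose $g$ of length $d-1$, and $c\in\cO_C$, such that $\{\bar u=\bar c\}$ dominates $\A^{d-1}$. If $U_\eta$ were empty, $u-c$ would be a unit after shrinking the base. The norm being multiplicative, $\bar u-\bar c$ would be a unit too, which is false. So $U$ has a Shilov point in $W_\eta$. By (1) it cannot have $a=d-1$.
\end{proof}

\begin{lemma}\label{convex}
Let $\Sigma\subseteq W_\eta$ be a compact set of points with $a=s$, and let $y\in W_\eta$. If $|u(y)|\le\sup_\Sigma|u|$ for all $u\in\cO(W)$, then $y\in\Sigma$.
\end{lemma}
\begin{proof}
By Zorn's lemma we may assume that $\Sigma$ is minimal among compact sets dominating $y$ in this sense. Let $\sup_\Sigma|u|=1$. At each point of $\Sigma$, the residue of $u$ is algebraic over $k(\bar g)$. By compactness, there is $Q\in\cO_C[g,u]$ with $\bar Q(\bar g,0)\ne0$ and $|uQ|<1$ on $\Sigma$. Thus $\Sigma$ is the disjoint union of the compact sets $\Sigma^0=\{|u|<1\}$ and $\Sigma^1=\{|Q|<1\}$, and $\Sigma^1\neq\emptyset$.

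If $|u(y)|<1$, then $|Q(y)|=1$, and multiplying by powers of $Q$ shows that $\Sigma^0$ dominates $y$. This contradicts minimality. So $|u(y)|=1$, and multiplying by powers of $u$ shows that $\Sigma=\Sigma^1$. Hence $|u(y)|=|u(x)|$ for all $x\in\Sigma$ and all $u$.
\end{proof}

In particular, suppose that $\xi\in W_\eta$ and $a(\xi)=s$. Then the sets $U_\eta$, for Weierstrass subsets $U\ni\xi$, form a neighborhood basis of $\xi$ in $W_\eta$.

\subsection{Nearby cycles.}
Affine \'etale $\ol W$-schemes lift uniquely to standard spaces over $W$. Let $\Psi=\Psi_W$ be pushforward along the resulting map of sites $W_{\text{\'et}}\to\ol W_{\text{\'et}}$. Idempotents lift, so $\cH^0\Psi\La=\La$. We use two facts about a smooth rigid affinoid $B$ over $C$.
\begin{itemize}
\item The complex $\Psi_B\La$ is constructible \cite{Ber}.
\item On bounded complexes, $\Psi_B\D\cong\D\Psi_B$; see \cite{GW} and \cite[\S C.2]{KHW}.
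\end{itemize}

Both facts pass to a retract $W$. Take $i$ and $r$ as in Lemma \ref{homotopy}. The composite $\Psi_W\La\to\bar r_*\Psi_B\La\to\Psi_W\La$ is an isomorphism, by part (1) of that lemma applied to the lifts of affine \'etale $\ol W$-schemes. This gives constructibility. Duality follows because $i$ is proper, $\bar i$ is a closed immersion, and $\bar i_*\Psi_W=\Psi_Bi_*$.

\begin{definition}
A bounded complex $A$ on $W$ is \emph{tame} if it is ULA over $C$ and $\Psi_UA$ is constructible for every standard $U\to W$. It has \emph{degree $\le m$} if $\Psi_UA\in\pD^{\le m}$ for all such $U$, where $\mathfrak p$ is the middle perversity.
\end{definition}

Tame complexes are stable under cones, direct summands and duality. They include $\La$ and $\omega$. They also include local systems of rank one, since these are summands of pushforwards of $\La$ from finite \'etale covers. A nonzero tame complex has finite degree, since cohomological dimensions are bounded in terms of $\dimtrg$ \cite[\S 22]{Sch}.

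The value groups of our points are divisible, so their inertia groups are pro-$p$.

\begin{lemma}\label{stalk}
If $\xi$ is weakly Shilov, then $\omega_{\bar\xi}\cong\La[2a(\xi)]$, with trivial action of inertia.
\end{lemma}
\begin{proof}
If $\xi$ is a Shilov point, the stalk of $\Psi A$ at $\spe(\xi)$ consists of the inertia invariants of $A_{\bar\xi}$. So $\Psi\La=\La$ near $\spe(\xi)$, and by duality $\Psi\omega=\La[2a(\xi)]$ there. The same holds on all \'etale neighborhoods of $\xi$, by Lemma \ref{dim}(2).
\end{proof}

Fix $g$ of length $s\ge0$, and a geometric point $\oeta$ over $\eta$. For $A$ tame and $U\subseteq W$ rational, put
\[\bH^j(U,A)=H^j(\ol U_\oeta,\Psi_UA).\]
This is a finite group. It is the cohomology of the pullback of $U$ to the limit of the lifts of the \'etale neighborhoods of $\oeta$. In particular, it is a presheaf in $U$ and depends only on $U_\eta$.

For $\xi\in W_\eta$ with $a(\xi)=s$, put $\bH^j(\xi,A)=\varinjlim_{U\ni\xi}\bH^j(U,A)$. As inertia is pro-$p$, this group vanishes if $H^j(A_{\bar\xi})=0$.

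If $A$ has degree $\le m$, then $\Psi_UA$ restricts to an object of $\pD^{\le m-s}$ on the affine scheme $\ol U_\oeta$. Artin's vanishing theorem \cite[\S4.1]{BBD} gives $\bH^j(U,A)=0$ for $j>m-s$. It also gives:
\begin{equation}\label{artin}
\bH^{m-s}(U,A)\to H^{m-s}(Y,\Psi A)\ \text{ is surjective for every closed }Y\subseteq\ol U_\oeta.
\end{equation}

\begin{lemma}\label{continuity}
Let $A$ be tame, and write $W_\rho=\{|f_1|\le\rho,\dots,|f_n|\le\rho\}$.
\begin{enumerate}
\item We have $\bH^j(W_\rho,A)=\varinjlim_{\rho'>\rho}\bH^j(W_{\rho'},A)$.
\item Suppose that $f_i\in\cO^\circ(W)$, and let $Y\subseteq\ol W$ be the common zero locus of the $\bar f_i$. Then $H^j(Y_\oeta,\Psi A)=\varprojlim_{\rho<1}\bH^j(W_\rho,A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $j$ is a quasicompact open immersion and $A$ is overconvergent, then $j_*j^*A$ is the restriction of $A$ to the closure of the image of $j$. This gives (1).

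For (2), let $j$ be the inclusion of $\spe^{-1}(\ol W\setminus Y)$. Let $\kappa$ be the inclusion of the complement of its closure, which is the tube $]Y[\,=\bigcup_{\rho<1}W_\rho$. The complex $A'=\D A$ is overconvergent, so there is a triangle $\kappa_!\kappa^*A'\to A'\to j_*j^*A'$. Dualizing and applying $\Psi$ gives a triangle
\[\bar j_!\bar j^*\Psi A\to\Psi A\to\Psi\kappa_*\kappa^*A.\]
The last term is supported on $Y$. Hence $R\Gamma(Y,\Psi A)=R\Gamma(]Y[,A)$.

For $b\in k^s$, apply this to the fiber $Y_b\subseteq\ol W$ and to each fiber $(\ol{W_\rho})_b\subseteq\ol{W_\rho}$. All the groups involved are finite, so we get
\[H^j(Y_b,\Psi A)=\varprojlim_{\rho<1} H^j((\ol{W_\rho})_b,\Psi A).\]
It suffices to use a sequence of radii. Since $k$ is uncountable, we can choose $b$ such that the pushforwards of all these complexes to $\A^s$ are lisse near $b$ and commute with base change there. The fibers at $b$ and at $\oeta$ are then compatibly isomorphic.
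\end{proof}

\section{Cohomology in the top degree}

\subsection{The Runge theorem.}

\begin{proposition}\label{runge}
Let $A$ be tame of degree $\le m$, and let $U\subseteq W$ be a Weierstrass subset. Then $\bH^{m-s}(W,A)\to\bH^{m-s}(U,A)$ is surjective.
\end{proposition}
\begin{proof}
We may assume that $U=W_{\rho_0}$, where $W_\rho=\{|f|\le\rho\}$. Fix a class on $U$. The radii $\rho\geq\rho_0$ for which it lifts to $W_\rho$ form an interval. This interval has no largest element, by Lemma \ref{continuity}(1).

Suppose that it contains $[\rho_0,\rho_1)$, and rescale so that $\rho_1=1$. The sets of lifts are finite and nonempty, so they have nonempty inverse limit. By Lemma \ref{continuity}(2), we get a class on $\{\bar f=0\}\subseteq(\ol{W_1})_\oeta$. It lifts to $W_1$ by \eqref{artin}. So the interval is unbounded.
\end{proof}

\begin{corollary}\label{germ}
Let $A$ be tame of degree $\le m$, and let $\xi\in W_\eta$ have $a(\xi)=s$. Then $\bH^{m-s}(W,A)\to\bH^{m-s}(\xi,A)$ is surjective. If the target vanishes, then $\bH^{m-s}(U,A)=0$ for some Weierstrass subset $U\ni\xi$.
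\end{corollary}
\begin{proof}
Use Proposition \ref{runge}, the remark after Lemma \ref{convex}, and the finiteness of $\bH^{m-s}(W,A)$.
\end{proof}

Next we show that the top degree is detected at points.

\begin{proposition}\label{detect}
Let $A\neq0$ be tame of degree exactly $m$. Let $s$ be the largest dimension of the support of $\pH^m\Psi_UA$, over all standard $U\to W$. Let $x\in\ol U$ be a point of dimension $s$ in such a support, and choose $g$ of length $s$ with $x$ over $\eta$. Then there is $\xi\in U^\an$ with
\[\spe(\xi)=x,\qquad a(\xi)=s,\qquad\bH^{m-s}(\xi,A)\neq0.\]
\end{proposition}
\begin{proof}
Write $G(V)=\bH^{m-s}(V,A)$ for rational $V\subseteq U$. By the choice of $s$, the top perverse cohomology of $\Psi_VA$ on $\ol V_\oeta$ has finite support. Artin vanishing therefore gives
\begin{equation}\label{punctual}
G(V)=\bigoplus_y H^{m-s}(\Psi_VA)_y,
\end{equation}
where $y$ runs over the closed points of $\ol V_\oeta$.

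We claim that a class $\alpha\in G(V)$ which vanishes on $\{|f|\le1\}$ and on $\{|f|\ge1\}$ is zero. Consider the radii $\rho\ge1$ such that $\alpha$ vanishes on $V_\rho=\{|f|\le\rho\}$. They form an interval with no largest element. Suppose that this interval contains $[1,\rho)$. By Lemma \ref{continuity}(2), $\alpha$ vanishes on the zero locus of the normalized reduction of $f$ in $(\ol{V_\rho})_\oeta$. It also vanishes on the complement, which is the reduction of $\{|f|=\rho\}$. By \eqref{punctual}, it vanishes on $V_\rho$. This proves the claim.

Now let $0\ne\alpha\in G(U)$ be supported over $x$. Suppose that every point of $U^\an$ has a rational neighborhood on which $\alpha$ vanishes. By Lemma \ref{continuity}(1), these may be taken to be Berkovich neighborhoods. A finite subcover is refined by a Laurent cover, and the claim gives $\alpha=0$ by induction. So $\alpha$ has a nonzero germ at some $\xi$.

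For each rational $V\ni\xi$, the point $\spe_V(\xi)$ must then lie under the finite support of $\alpha|_V$ in \eqref{punctual}. Hence $\spe_U(\xi)=x$ and $a(\xi)=s$.
\end{proof}

\begin{corollary}\label{vanishing}
Let $d=\dim W$. A local system of rank one on $W$ has degree $\le d$. Consequently $\Psi_U\omega\in\pD^{\ge-d}$ for all standard $U\to W$, and $\omega\in D^{\ge-2d}$.
\end{corollary}
\begin{proof}
For a sheaf in degree $0$, Proposition \ref{detect} gives $m=s=a(\xi)\le d$. The rest follows by duality.
\end{proof}

\subsection{The moving lemma.}
Write $W$ as a retract of $M=B\times\B^I$, with retraction $r$. Regard $M$ as \'etale over a polydisc, with coordinates $t$. Let $P$ be a subpolydisc obtained by imposing $|t_j|\le\epsilon$ for finitely many $j$.

The map $(x,x')\mapsto(x,t(x')-t(x))$ is \'etale, and it identifies the diagonal of $M$ with the zero section. So for $P$ sufficiently small, it identifies a neighborhood of the diagonal with $M\times P$. We write the inverse as $(x,c)\mapsto(x,x+c)$, and put
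\[\mu:W\times P\to W,\qquad\mu(x,c)=T_c(x)=r(x+c).\]

For $P$ sufficiently small, $\mu$ reduces to the projection. It then lifts to the lift of any affine \'etale $\ol W$-scheme. For $c\in P(C)$, the map $T_c$ is the end of the small homotopy $(x,\lambda)\mapsto\mu(x,\lambda c)$. So $T_c$ is proper, and by the dual of Lemma \ref{homotopy}(1),
\begin{equation}\label{trace}
\text{the trace $T_{c*}\omega\to\omega$ induces the identity of $\bH^j(W,\omega)$.}
\end{equation}

\begin{lemma}\label{move}
Let $\xi\in W_\eta$ have $a(\xi)=s$, and suppose that $\omega_{\bar\xi}\not\cong\La[2\dim_\xi W]$. Let $\Sigma\subseteq W_\eta$ be a compact set of points with $a=s$. For every sufficiently small $P$, there are $c\in P(C)$ and $h\in\cO(W)$ with $|h(T_c\xi)|>\sup_\Sigma|h|$.
\end{lemma}
\begin{proof}
Let $y\in W_\eta$ be the image under $\mu$ of the Gauss point of $P$ over $\cH(\xi)$. Suppose that $a(y)>s$. By Lemma \ref{convex}, there is $h$ with $|h(y)|>\sup_\Sigma|h|$. Since $k$ is infinite, $\mu^*h$ attains its Gauss norm over $\cH(\xi)$ at some $c\in P(C)$, and we are done.

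It remains to exclude the case $a(y)=s$. Every point of $\mu(\xi\times P)$ is dominated by $y$. So in this case Lemma \ref{convex} gives $\mu(\xi\times P)=\{\xi\}$ on points of rank one.

Choose $u_1,\dots,u_n\in\cO(W)$ such that
\[\mathcal N=\{(x,x'):|u_j(x)-u_j(x')|\le1\text{ for all }j\}\subseteq W\times W\]
lies in the neighborhood of the diagonal considered above. On $\mathcal N$ we have $x'=x+c$ with $c\in P$, and therefore $x'=r(x')=\mu(x,c)$.

Let $C'\supseteq\cH(\xi)$ be a large field, and let $N\subseteq W_{C'}$ be the fiber of the first projection $\mathcal N\to W$ over $\xi$. It is a nonempty rational subset, and all of its points of rank one map to $\xi$. The dualizing complex commutes with base change. So Lemma \ref{stalk}, applied on $N$, gives $\omega_{\bar\xi}\cong\La[2e]$ with $e=\dim N$.

By Lemma \ref{dim}(2), $e\le\dim_\xi W$. Conversely, Lemma \ref{dim}(3) shows that the fibers of $\mathcal N$ over some rational $U\ni\xi$ have dimension $\le e$. By Lemma \ref{dim}(4), the fiber over some $C$-point of $U$ has dimension at least $\dim U$. Hence $e=\dim_\xi W$, contrary to the hypothesis.
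\end{proof}

The following is the central step of the proof.

\begin{proposition}\label{key}
Suppose that $\omega$ has degree $\le m$. Let $\xi\in W_\eta$ have $a(\xi)=s$. If $\xi$ is not weakly Shilov, then $\bH^{m-s}(\xi,\omega)=0$.
\end{proposition}
\begin{proof}
Put $e=\dim_\xi W$, so that $e>s$. There is a weakly Shilov point with $a=e$, so $m\ge-e$ by Lemma \ref{stalk}. If $\omega_{\bar\xi}\cong\La[2e]$, the result follows from $m-s>-2e$.

Otherwise, Lemma \ref{move} gives $T=T_c$ and $h_0$ with $|h_0(\xi)|<|h_0(T\xi)|=1$. Put $h=T^*h_0$. The residue of $h$ at $\xi$ is nonzero and algebraic over $k(\bar g)$. So there is $Q\in\cO_C[g,h]$ with $\bar Q(\bar g,0)\neq0$ and $|Q(\xi)|<1$.

Choose $\delta<1$ larger than $|h_0(\xi)|$ and $|Q(\xi)|$. Over $\eta$, the Weierstrass subset $\{|h|\le1,\ |hQ|\le\delta\}$ is the disjoint union of
\[W^0=\{|h|\le\delta\}\quad\text{and}\quad W^1=\{|h|\le1,\ |Q|\le\delta\}.\]
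We have $\xi\in W^1$. Also $W^0=T^{-1}(V)$, where $V=\{|h_0|\le\delta\}$ contains $\xi$.

By Proposition \ref{runge} and Corollary \ref{germ}, any element of $\bH^{m-s}(\xi,\omega)$ is the germ of a class $\alpha\in\bH^{m-s}(W,\omega)$ with $\alpha|_{W^0}=0$. The trace $T_*\alpha$ then vanishes on $V$. But $T_*\alpha=\alpha$ by \eqref{trace}, so the germ of $\alpha$ at $\xi$ is zero.
\end{proof}

\section{A criterion at the Shilov boundary}

Let $W$ be a nonempty retract of dimension $d$, and let $\sigma\in H^{-2d}(W,\omega)$. We view $\sigma$ as a map $\La[2d]\to\omega$. By Corollary \ref{vanishing}, it is also a section of the lowest cohomology sheaf $\cH^{-2d}\omega$, which is overconvergent. Note that $\sigma$ automatically vanishes at weakly Shilov points with $a<d$.

\begin{proposition}\label{criterion}
Suppose that $\sigma$ is not an isomorphism.
\begin{enumerate}
\item The section $\sigma$ vanishes at some weakly Shilov point. Let $e$ be the least value of $a$ at such a point. Then $\omega$ has degree $\le-e$.
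\item The section $\sigma$ vanishes at a Shilov point of $W$ with $a=e$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K$ be the cone of $\sigma$, and let $m$ be its degree.

\emph{Step 1: the top degree.} The map $\sigma$ is its own dual up to shift, so $\D K\cong K[-2d-1]$. Suppose that $m\le-d-1$. Then each $\D\Psi_UK$ lies both in $\pD^{\ge d+1}$ and in $\pD^{\le d}$, so it vanishes. This is impossible, since $K\neq0$. Thus $m\ge-d$. By Corollary \ref{vanishing}, both $\La[2d]$ and $\omega$ have degree $\le m$.

Take $U$, $x$, $s$ and $\xi$ as in Proposition \ref{detect} for $K$. The map $\bH^{m-s}(\xi,\omega)\to\bH^{m-s}(\xi,K)$ is surjective. So $\xi$ is weakly Shilov, by Proposition \ref{key}. Lemma \ref{stalk} now gives $m=-s$ and $\sigma_\xi=0$. Conversely, a weakly Shilov zero $\xi'$ of $\sigma$ forces $m\ge-a(\xi')$. Hence $s=e$ and $m=-e$, which proves (1).

Call a point \emph{extremal} if it is a weakly Shilov zero of $\sigma$ with $a=e$. By Lemma \ref{dim}(1), the point $\xi$ above is a Shilov point of $U$. So we have also shown:
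\begin{itemize}
\item[$(*)$] If $U$ has no extremal Shilov point, then the support of $\pH^m\Psi_UK$ has dimension $<e$.
\end{itemize}

\emph{Step 2: limits of extremal points.} Write $W_\rho=\{|f|\le\rho\}$. Suppose that $\rho_j\to1$, and that $W_{\rho_j}$ has an extremal Shilov point $\xi_j$ which is not a Shilov point of $W$. By Lemma \ref{dim}(1) and the proof of Lemma \ref{dim}(2), $\dim\spe_W(\xi_j)=e-1$. Since $k$ is uncountable, there is $g$ of length $s=e-1$ with $\xi_j\in W_\eta$ for all $j$. For any such $g$, we claim that
\begin{equation}\label{edge}
\bH^{m-s}(\{|f|=1\},K)\neq0.
\end{equation}

The component of $\ol{W_{\rho_j}}$ belonging to $\xi_j$ is finite over $\ol{\{\spe_W\xi_j\}}\times\A^1$. So it gives an irreducible closed curve $\Gamma$ in the geometric generic fiber of the reduction of $\{|f|=\rho_j\}$, and $\Gamma$ is finite over $\mathbb G_m$. Put $F=\Psi K|_\Gamma$. We show that $H^{m-s}(\Gamma,F)\ne0$.

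If the sheaf $\cH^{m-s}F$, which has finite support, is nonzero, this is clear. Otherwise $H^{m-s}(\Gamma,F)=H^1(\Gamma,\cH^{-2e}F)$. The sheaf $\cH^{-2e}F$ is generically $\La$, so this group surjects onto $H^1$ of the normalization of $\Gamma$. The latter is nonzero, as the normalization has at least two punctures.

By \eqref{artin}, $\bH^{m-s}(\{|f|=\rho_j\},K)\neq0$. By Proposition \ref{runge}, the annuli $\{\lambda^{-1}\le|f|\le\lambda\}$, for $\lambda>1$, have nonzero $\bH^{m-s}$ and surjective restriction maps. These groups are finite, so their colimit is nonzero. Now \eqref{edge} follows from Lemma \ref{continuity}(1).

\emph{Step 3: moving to the boundary.} By overconvergence and Lemma \ref{dim}(3), each extremal point has a Berkovich open neighborhood $V$ on which $\sigma=0$ and $a\le e$. All weakly Shilov points of $V$ are extremal. A small Weierstrass neighborhood of a $C$-point of $V$ therefore has an extremal Shilov point. We remove the inequalities defining it one at a time. It suffices to show that if some $W_{\rho_0}$ has an extremal Shilov point, then so does $W$.

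Suppose first that $W_\rho$ has an extremal Shilov point $\xi$, with neighborhood $V$ as above. There is $h\in\cO(W)$ with $|h(\xi)|=1$ and with $|h|<1$ on $W_\rho^\an\setminus V$. By compactness, $|h|<1$ on $W_{\rho'}^\an\setminus V$ for $\rho'>\rho$ close to $\rho$. So $W_{\rho'}$ has a Shilov point in $V$, and this point is extremal.

Suppose next that $\rho_j$ increases to $\rho$, and that each $W_{\rho_j}$ has an extremal Shilov point $\xi_j$, while $W_\rho$ has none. We may assume that $\rho=1$ and $W=W_1$. Choose $g$ as in Step 2. By $(*)$, the support of $\pH^m\Psi K$ meets $\ol W_\eta$ in a finite set. Choose $h\in\cO^\circ(W)$ such that $\bar h$ is a unit on $\{\bar f=0\}_\eta$ and vanishes at the points of this finite set where $\bar f\neq0$. Then $\{|h|=1\}$ contains all the $\xi_j$, and
\[\bH^{m-s}(\{|f|=|h|=1\},K)=0.\]
This contradicts \eqref{edge} for the space $\{|h|=1\}$.

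Thus the property holds for all $\rho\ge\rho_0$, and $W_\rho=W$ for large $\rho$.
\end{proof}

\begin{corollary}\label{consequences}
\begin{enumerate}
\item If $\sigma$ is nonzero at all Shilov points of $W$, it is an isomorphism.
\item Let $e$ be the least dimension of a component of $\ol W$. Then all weakly Shilov points have $a\ge e$, and $\omega$ has degree $\le-e$.
\item If $\ol W$ is equidimensional and $\Psi\La=\La$, then $\omega\cong\La[2d]$.
\item If $\omega$ is invertible on a rational subset containing $\xi$, it is invertible on a Berkovich neighborhood of $\xi$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) is immediate, and (2) is the case $\sigma=0$. In (3), $\Psi\omega$ is the dualizing complex of $\ol W$, and we apply (1) to the fundamental class of $\ol W$.

For (4), we use overconvergence and Lemma \ref{dim}(3). After passing to a finite \'etale cover of a Berkovich neighborhood of $\xi$, we may assume that there is $\sigma\in H^{-2d}(W,\omega)$, with $d=\dim W$, which is an isomorphism on a Weierstrass subset containing $\xi$. We relax the inequalities one at a time. So suppose that $\sigma$ is an isomorphism on $W_1=\{|f|\le1\}$, but on no $W_\lambda$ with $\lambda>1$.

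The integer $e$ attached to $W_\lambda$ is constant for $\lambda$ near $1$, and we replace $W$ by such a $W_\lambda$. For $\rho_j$ decreasing to $1$, each $W_{\rho_j}$ has an extremal Shilov point $\xi_j$, and $1<|f(\xi_j)|\le\rho_j$. Only finitely many $\xi_j$ can be Shilov points of $W$. So \eqref{edge} holds, contradicting $K|_{W_1}=0$.
\end{proof}

\section{The main theorem}

\subsection{Over a field.}

\begin{theorem}\label{absolute}
If $W$ is a retract over a large field, then $\omega$ is invertible.
\end{theorem}
\begin{proof}
Let $\Sigma\subseteq W^\an$ be the set of points with no rational neighborhood on which $\omega$ is invertible. By Corollary \ref{consequences}(4), it is closed, and it suffices to show that it is empty. Its formation is compatible with \'etale maps. It contains no weakly Shilov point, by Corollary \ref{consequences}(3), because $\Psi\La=\La$ on a dense open subset of every reduction.

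Suppose that $\Sigma\neq\emptyset$. Choose $\xi\in\Sigma$ with $s=a(\xi)$ maximal, and put $d=\dim_\xi W>s$. We freely replace $W$ by neighborhoods of $\xi$. We may assume that $\dim W=d$ and that $\xi\in W_\eta$, for some $g$ of length $s$. If $\omega_{\bar\xi}\cong\La[2d]$, we also pass to an \'etale neighborhood carrying a section $\sigma$ that generates this stalk.

\emph{Step 1: equidimensionality.} We may assume that every component of $\ol W$ contains $\spe(\xi)$, and hence has dimension $>s$. By Corollary \ref{consequences}(2), $\omega$ has degree $\le-s-1$. By Proposition \ref{key} and Corollary \ref{germ}, we may assume that $\bH^{-2s-1}(W,\omega)=0$. We may further assume that $\ol W_\eta$ is connected, and that every component of $\ol W$ dominates $\A^s$.

By \eqref{artin}, the stalks of $\Psi\omega$ at closed points $y\in\ol W_\oeta$ vanish in degrees $\ge-2s-1$. Dually, $H^i_y(\Psi\La)=0$ for $i\le1$. So idempotents extend across closed points, and $\ol W_\eta$ stays connected after removing finitely many closed points.

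All points of the compact set $\Sigma\cap W_\eta$ have $a=s$. So each $\bar v_j$ satisfies on this set a single nonzero polynomial relation over $k[\bar g]$. After shrinking the base, these relations hold on $\Sigma$. Thus $\spe(\Sigma)$ lies in a closed subset $Z\subseteq\ol W$ with $Z_\eta$ finite.

Put $W^\circ=\spe^{-1}(\ol W\setminus Z)$. Then $\omega$ is invertible on $W^\circ$. The set $W^\circ_\eta$ is connected and contains all the Shilov points of $W$. By Lemma \ref{stalk}, these points have the same value of $a$, which must be $d$. By Corollary \ref{consequences}(2), all weakly Shilov points have $a=d$. Hence, away from $\Sigma$, we have $\omega=L[2d]$ for a local system $L$ of rank one.

\emph{Step 2: the case $\omega_{\bar\xi}\cong\La[2d]$.} Since $\Psi\omega\in\pD^{\ge-d}$, a section of $\cH^{-2d}\Psi\omega$ that vanishes at all generic points is zero. So $\sigma$ is nonzero at some Shilov point. It is then nonzero on the connected set $W_\eta^\circ$, and hence at all Shilov points. By Corollary \ref{consequences}(1), $\sigma$ is an isomorphism, which contradicts $\xi\in\Sigma$.

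\emph{Step 3: the case $d=s+1$.} The sheaf $\La$ has degree $\le d$, and $\bH^1(\xi,\La)=0$. By Corollary \ref{germ}, we may assume that $\bH^1(W,\La)=0$. By \eqref{artin}, we then have $\Psi\La=\La$ on the curve $\ol W_\oeta$. After shrinking the base, this holds on $\ol W$. Corollary \ref{consequences}(3) gives a contradiction.

\emph{Step 4: the remaining case.} Now $d\ge s+2$ and Lemma \ref{move} applies to $\xi$. The map $\mu$ preserves the quasicompact space $W^\circ$. Choose $P$ so small that $\mu^*L\cong\mathrm{pr}^*L$ on $W^\circ\times P$. Lemma \ref{move} gives $T=T_c$ and $h$ with $|h(T\xi)|=1$ and $|h|<1$ on $\Sigma\cap W_\eta$. After shrinking the base, $|h|<1$ on $\Sigma$.

Put $f=T^*h$, and $U_\rho=\{|f|\ge\rho\}$ for $\rho\ge1$. Then $\xi\in U_1$, and the local system $T^*L$ is defined on $U_1\cup W^\circ$. Consider
\[A=\omega[-2d]\otimes(T^*L)^{-1},\]
which is tame on $U_1$. The isomorphism $T^*L\cong L$ on $W^\circ$ is a nowhere vanishing section $\tau$ of $A$ over $W^\circ$. We claim that $\tau|_{U_\rho\cap W^\circ}$ extends to an element of $\bH^0(U_\rho,A)$, for every $\rho\ge1$.

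Fix $\rho$, and work on $(\ol{U_\rho})_\oeta$. This scheme has pure dimension $d-s\ge2$. By the dual of Corollary \ref{vanishing}, the complex $F=\Psi A$ lies in $\pD^{\ge d-s}$ on it. Let $u$ be a scalar multiple of $1/f$ with $|u|=\rho/|f|$. Let $\Gamma$ be the preimage of $Z$. It is finite over $\A^1$ via $\bar u$, so it has dimension at most $1$.

The perversity bound shows that $\cH^i_\Gamma F=0$ for $i\le0$, and that $\cH^1_\Gamma F$ has no nonzero section with finite support. So an extension of $\tau$ is unique, and the obstruction to its existence is a section $\partial\tau$ of $\cH^1_\Gamma F$.

The claim is trivial for large $\rho$, where $U_\rho$ is empty. If it holds for some $\rho>1$, it holds for slightly smaller radii, by Lemma \ref{continuity}(1). It remains to prove it for $\rho$, assuming it for all $\rho'>\rho$.

By uniqueness and Lemma \ref{continuity}(2), we obtain a section $\tau'$ of $\cH^0F$ on $Y=\{\bar u=0\}$, which agrees with $\tau$ on $Y\setminus\Gamma$. Let $y$ be a point of the finite set $Y\cap\Gamma$. Each branch of $(\ol{U_\rho})_\oeta$ at $y$ has dimension at least $2$, so it meets $Y\setminus\Gamma$. The germ of $\tau'$ at $y$ therefore agrees with $\tau$ at the generic point of each branch, and hence everywhere off $\Gamma$. So $\partial\tau$ vanishes near $y$.

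Every one-dimensional component of $\Gamma$ surjects onto $\A^1$, and so meets $Y$. Thus $\partial\tau$ has finite support, and is zero. This proves the claim.

For $\rho=1$, we obtain a section of $A$ on an \'etale neighborhood of $\xi$, pulled back to $U_1$ from an \'etale neighborhood of $\oeta$. After shrinking the latter, the section is nonzero at all Shilov points, since these then lie over $W^\circ$. Pass to a finite \'etale cover trivializing $T^*L$. Corollary \ref{consequences}(1) shows that $\omega$ is invertible there, which contradicts $\xi\in\Sigma$.
\end{proof}

Invertibility can be checked v-locally, and $\omega$ commutes with base change. So Theorem \ref{absolute} holds over every algebraically closed $C$. By Lemma \ref{stalk}, if $W$ is connected, then $\omega$ is locally $\La[2\dim W]$.

\begin{proof}[Proof of Theorem \ref{field}]
The space $X$ is a retract in our sense. Put $d'=\dim\ol X$. By what was just said, $\omega$ is locally $\La[2d']$, and every nonempty rational subset has a reduction of dimension $d'$.

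A chain of specializations in $X$ gives a chain of valuations over $k$ on the residue field of some $\cH(\xi)$. This field has transcendence degree at most $d'$, because any algebraically independent elements of it appear in the reduction of a rational subset. Conversely, a $d'$-dimensional component of the reduction of any rational subset carries a valuation of rank $d'$. This gives $d=d'$, and proves (1) and (2).

Cohomology is invariant under algebraically closed extensions of $C$ \cite[\S 19]{Sch}. So (3) follows from Corollary \ref{vanishing} and Artin vanishing on $\ol X$.
\end{proof}

\subsection{In families.}\label{families}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{local} and \ref{homotopy}(3), it suffices to show that $\omega$ is invertible for a retract $f:W\to S$. We may assume that $S$ is strictly totally disconnected. Let $S_0=\Spa(C,C^+)$ be a connected component of $S$, with rank one point $b$. We work near a point of $W$ over $S_0$. Shrinking $S$ will mean passing to an open and closed neighborhood of $S_0$.

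By Theorem \ref{absolute}, $\omega$ is invertible on $W_b$. The spaces $W_b$ and $W_{S_0}$ have the same ring of functions. So we may shrink $S$, and pass to a finite \'etale cover of an open and closed subset of $W$, in such a way that $\omega|_{W_b}\cong\La[2d]$, with $d=\dim W_b$. By overconvergence, this isomorphism extends to $W_{S_0}$. After shrinking $S$, it extends to a map $\sigma:\La[2d]\to\omega$ on $W$.

The cone $K$ of $\sigma$ is ULA and vanishes on $W_{S_0}$. So $f_!K$ is perfect-constructible and vanishes on $S_0$. Shrinking $S$, we may assume that $f_!K=0$. By Lemma \ref{dim}(3), we may also assume that all fibers have dimension at most $d$.

Let $W'$ be a connected component of the fiber over any rank one point of $S$. Then $R\Gamma_c(W',K)=0$. Since $\D K\cong K[-2d-1]$, we also have $R\Gamma(W',K)=0$. Hence $\sigma$ is a nonzero element of $H^{-2d}(W',\omega)$.

By Theorem \ref{absolute}, $\omega|_{W'}=L[2d']$ for a local system $L$ of rank one and some $d'\le d$. This forces $d'=d$, and $\sigma$ is an isomorphism on $W'$. So the overconvergent complex $K$ vanishes at all points of rank one, and $K=0$.
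\end{proof}

\end{document}
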